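\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{inttheo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\H{{\rm H}}
\def\R{{\rm R}}
\def\O{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\tK{\widetilde{\mathcal K}}
\def\bD{\overline D}
\def\bPic{{\bf Pic}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
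\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\title{On supersingular abelian varieties and direct factors of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\begin{abstract}
\noindent
Let $E$ be a supersingular elliptic curve in characteristic $p$. We show that the quotient of $E^{p+1}$ by a generic subgroup $\alpha_p$ is not a direct factor of a product of Jacobians, even over an algebraically closed field. The same is true when $E$ is any non-ordinary abelian variety. We also construct a supersingular principally polarised abelian variety $(A,\theta)$ of dimension $2p$ on which $\theta^c/c!$ is not algebraic for $p\leq c<2p$. Hence the integral Tate conjecture fails for supersingular abelian varieties in every positive characteristic. The obstruction is a differential on the $p$-th page of the Leray spectral sequence for the coherent cohomology of a Moret-Bailly family. We compute it and prove that it survives every projective surjective base change.
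\end{abstract}

\section*{Introduction}

An abelian variety $A$ over an algebraically closed field is an isogeny factor of a Jacobian, so multiplication by some positive integer on $A$ factors through a product of Jacobians. The integers with this property form an ideal, whose positive generator we denote by $j(A)$. Thus $j(A)=1$ exactly when $A$ is a direct factor of a product of Jacobians. If $A$ has dimension $g$ and a principal polarisation $\theta$, this is equivalent to the algebraicity of the minimal class $\theta^{g-1}/(g-1)!$, by work of Beckmann--de Gaay Fortman \cite{BGF} and Voisin \cite{V} over $\C$, and of Scavia--Suzuki \cite{SS} in general. So $j(A)$ tests the integral Hodge and Tate conjectures for $1$-cycles.

Petrov and Skorobogatov \cite{PS} found an abelian surface over $\Q$ which is not a direct factor of a product of Jacobians of pointed curves over $\Q$. They showed that its Hochschild--Serre spectral sequence has a non-zero differential, and that this cannot happen for such Jacobians. Their obstruction is a Galois cohomology class, so it vanishes after a finite extension of the ground field. The first examples with $j(A)>1$ are due to Engel, de Gaay Fortman and Schreieder. For a very general complex principally polarised abelian variety of dimension $g$ they proved that $j(A)$ is even if $g\geq4$ \cite{EGFS}, and divisible by $3$ if $g\geq6$ \cite{EGFS2}. Their method rests on monodromy around degenerate fibres and on the combinatorics of matroids.

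We show that in characteristic $p$ the obstruction of \cite{PS} has an analogue in coherent cohomology which persists over the algebraic closure. It gives examples for every prime $p$, in families that have neither degenerate fibres nor $\ell$-adic monodromy. The simplest ones are obtained from a power of an elliptic curve by one isogeny of degree $p$.

\begin{inttheo}[Theorem \ref{main}]\label{i1}
Let $k\subset K$ be algebraically closed fields of characteristic $p>0$. Let $B$ be an abelian variety over $k$, and let $G\subset B_K$ be a subgroup scheme isomorphic to $\alpha_p$. Suppose that the field of definition of the line $\Lie G\subset\Lie B\otimes_kK$ has transcendence degree at least $p$ over $k$. Then $p$ divides $j(B_K/G)$. In particular, $B_K/G$ is not a direct factor of a product of Jacobians.
\end{inttheo}

Such a subgroup $G$ exists, for a suitable $K$, as soon as $B$ contains $\alpha_p^{p+1}$. So $B$ can be the $(p+1)$-th power of any non-ordinary abelian variety. For a supersingular elliptic curve $E$, the generic quotient $A=E^g/\alpha_p$ has $j(A)=p$ when $g>p$. This bound is sharp to within one, because $j(A)=1$ when $g<p$, see Proposition \ref{converse}.

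Our second result concerns algebraic cycles on principally polarised varieties.

\begin{inttheo}[Theorem \ref{tate}]\label{i2}
For every prime $p$ there is a supersingular principally polarised abelian variety $(A,\theta)$ of dimension $2p$ over an algebraically closed field of characteristic $p$ with the following property. For $p\leq c\leq 2p-1$ and $m\in\Z$, the class $m\theta^c/c!$ is numerically equivalent to a cycle with integer coefficients if and only if $p$ divides $m$.
\end{inttheo}

The classes $\theta^c/c!$ are integral in crystalline cohomology, so the $p$-adic integral Tate conjecture fails for $A$ in these codimensions. To our knowledge, no supersingular abelian variety was previously known to violate it or to have $j(A)>1$. For $p=2$ and $p=3$ the dimension $2p$ is optimal, see Remark \ref{optimal}.

Here is the argument for Theorem \ref{i1} when $B=E^{p+1}$. The quotients $B/\alpha_p$ form an abelian scheme over $\P^p$. Let $\pi$ be the structure morphism of its dual. The complex $\R\pi_*\O$ is built from the line bundles $\O,\O(-1),\ldots,\O(1-p)$, whereas the sheaf $\R^1\pi_*\O$ has $\O(-p)$ as a direct summand. After twisting by $\O(-1)$, the complex has no cohomology on $\P^p$, but the sheaf has non-zero $\H^p$. Hence $\R^1\pi_*\O[-1]$ is not a direct summand of $\R\pi_*\O$. If the geometric generic fibre were a direct factor of a product of Jacobians, restriction to the curves would split off this summand after some projective surjective base change $f\colon T\to\P^p$. In characteristic $p$ the sheaf $\O_{\P^p}$ is a direct summand of $\R f_*\O_T$, {\em whatever the degree of $f$}. So the splitting would descend to $\P^p$, a contradiction.

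The first step of this argument is a case of a general formula.

\begin{inttheo}[Theorem \ref{formula}]\label{i3}
Let $B$ be an abelian variety over $k$ and let $S$ be a $k$-variety. Let $W$ be a subbundle of $\Lie B\otimes\O_S$ contained in the Lie algebra of a subgroup $\alpha_p^a\subset B$, and let $G_W\subset B_S$ be the corresponding subgroup scheme of height one. For the dual $\pi\colon(B_S/G_W)^\vee\to S$ of the quotient, $\R\pi_*\O$ is quasi-isomorphic to the Koszul complex $\wedge^\bullet\Lie B\otimes\O_{G_W}^\vee$.
\end{inttheo}

The second step is a coherent counterpart of \cite[Theorem 3]{PS}. It is essential that it holds over a complete base.

\begin{inttheo}[Theorem \ref{jac}]\label{i4}
Let $\cA$ be an abelian scheme over a projective $k$-variety $S$, with geometric generic fibre $A$. Suppose that $j(A)$ is prime to $p$. Then there is a projective variety $T$ surjecting onto $S$ such that, for $\pi\colon\cA_T^\vee\to T$, some morphism $\R\pi_*\O\to\R^1\pi_*\O[-1]$ induces the identity on cohomology in degree $1$.
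\end{inttheo}

The families in Theorem \ref{i3} go back to Moret-Bailly \cite{MB2}. R\"ossler and Schr\"oer \cite{RS} studied them over projective spaces of higher dimension, and observed that a Leray differential $d_r$ can be non-zero only if $p-1$ divides $r-1$. Petrov \cite{P} showed that the cohomology complex of an abelian variety with a group action can fail to decompose between degrees $1$ and $p$. Our obstruction is a relative of his class $\alpha$. To prove that it survives base change we use the test element argument of Hochster and Huneke \cite{HH}, and the splitting property studied by Bhatt \cite{B} under the name of derived splinters.

Lifting our examples gives consequences over $\C$, see Corollary \ref{complex}. For example, there are complex abelian {\em threefolds} which are not direct factors of products of Jacobians. We also recover the two divisibility theorems of \cite{EGFS,EGFS2} quoted above. The method needs a complete base of dimension at least $p$, so it says nothing about abelian varieties defined over $\overline\F_p$ or $\overline\Q$.

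\medskip

{\bf Notation.} Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $F$ is the absolute Frobenius. Varieties are integral. A Jacobian is that of a smooth, projective, connected curve. A subbundle is a subsheaf which is locally a direct summand. For a vector bundle $W$ we write $D^iW=(\Sym^iW^\vee)^\vee$ for its divided powers, $\P(W)$ for the bundle of lines in $W$, and $\O(-1)$ for the tautological line bundle on $\P(W)$. Morphisms between complexes are taken in the derived category, and $\cH^i$ denotes cohomology sheaves.

\section{Moret-Bailly families}\label{s1}

Let $B$ be an abelian variety of dimension $g$ over $k$. Put $H=\Lie B$, and let $H_0\subset H$ be the kernel of the $p$-th power operation. It is the Lie algebra of a subgroup $N\simeq\alpha_p^a$ of $B$, which we identify with the Frobenius kernel of the vector group $H_0$.

Let $S$ be a $k$-variety and let $W\subset H_0\otimes\O_S$ be a subbundle. The Frobenius kernel of the vector group $W$ is a finite flat subgroup scheme $G_W\subset N_S$. Its algebra of functions is the graded $\O_S$-algebra
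$$\O_{G_W}=\Sym(W^\vee)/(x^p\mid x\in W^\vee).$$
The quotient $\cA_W=B_S/G_W$ is an abelian scheme over $S$, and its formation commutes with base change. Subgroup schemes of height one are determined by their Lie algebras. Hence, over a field $K\supset k$, the subgroups of $B_K$ isomorphic to $\alpha_p$ are exactly the $G_W$ for lines $W\subset H_0\otimes K$.

Write $\O_{G_W}^\vee=\bigoplus_i\bD^iW$, where $\bD^iW\subset D^iW$ is dual to the component of degree $i$. We have $\bD^iW=D^iW$ for $i<p$, and there is an exact sequence
\begin{equation}\label{frob}
0\to\bD^pW\to D^pW\to F^*W\to0.
\end{equation}
Let $e_1,\ldots,e_g$ be a basis of $H$, with dual basis $x_1,\ldots,x_g$. Through $H^\vee\to W^\vee$ each $x_s$ acts on $\O_{G_W}^\vee$, lowering the degree by $1$. For $n\geq0$ let $\cK_n(W)$ be the complex
$$\bD^nW\to H\otimes\bD^{n-1}W\to\cdots\to\wedge^{n-1}H\otimes W\to\wedge^nH\otimes\O_S$$
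in degrees $[0,n]$, with differential $\eta\otimes w\mapsto\sum_s(e_s\wedge\eta)\otimes x_sw$.

\begin{theo}\label{formula}
Let $\pi\colon\cA_W^\vee\to S$ be the dual abelian scheme of $\cA_W$. Then
$$\R\pi_*\O\simeq\bigoplus_{n\geq0}\cK_n(W).$$
\end{theo}

\begin{proof}
Let $e$ be the zero section of $\cA_W$ and let $\cP$ be the normalised Poincar\'e bundle on $\cA_W\times_S\cA_W^\vee$. By Mumford's theorem \cite[\S13]{Mum}, in the relative form \cite[\S1]{L}, the derived direct image of $\cP$ on $\cA_W$ is $e_*\Lambda[-g]$ for a line bundle $\Lambda$ on $S$. Base change along $e$ gives
$$\R\pi_*\O\simeq\Lambda\otimes{\rm L}e^*e_*\O_S[-g].$$
The isogeny $\varphi\colon B_S\to\cA_W$ is flat, so $\varphi^*e_*\O_S=\O_{G_W}$. If $e_B$ is the zero section of $B_S$, then $e=\varphi\circ e_B$, and therefore ${\rm L}e^*e_*\O_S\simeq{\rm L}e_B^*\O_{G_W}$.

Choose local parameters at the origin of $B$ so that the first $a$ of them restrict to the standard coordinates on $N\simeq\alpha_p^a$ and the others vanish on $N$. Their differentials form a basis $x_1,\ldots,x_g$ of $H^\vee$, and the $s$-th parameter restricts on $G_W$ to the image of $x_s$ in $W^\vee$. Near the zero section, the Koszul complex of these parameters resolves $e_{B*}\O_S$. It follows that ${\rm L}e_B^*\O_{G_W}[-g]$ is represented by $\wedge^\bullet H\otimes\O_{G_W}$, in degrees $[0,g]$, with differential $\sum_s(e_s\wedge-)\otimes x_s$.

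The top component $\Sigma$ of the graded algebra $\O_{G_W}$ is a line bundle, and multiplication followed by projection to $\Sigma$ is a perfect pairing. Thus $\O_{G_W}\simeq\O_{G_W}^\vee\otimes\Sigma$ as $\O_{G_W}$-modules, and we obtain
$$\R\pi_*\O\simeq\Lambda\otimes\Sigma\otimes\bigoplus_n\cK_n(W).$$
The sheaf $\cH^0$ of the direct sum consists of the sections of $\O_{G_W}^\vee$ killed by the augmentation ideal, so it equals $\bD^0W=\O_S$. Since $\pi_*\O=\O_S$, the line bundle $\Lambda\otimes\Sigma$ is trivial.
\end{proof}

We shall only need the summand $\cK_p(W)$. Put $M=(H\otimes\O_S)/W$ and consider the Koszul sequence
\begin{equation}\label{koszul}
0\to D^pW\to H\otimes D^{p-1}W\to\cdots\to\wedge^pH\otimes\O_S\to\wedge^pM\to0.
\end{equation}
It is exact: after a local splitting $H\otimes\O_S=W\oplus M$, this follows by duality from the Koszul resolution of $\O_S$ over $\Sym(W^\vee)$. Let $\tK$ be the complex, in degrees $[0,p]$, obtained from (\ref{koszul}) by omitting $\wedge^pM$.

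\begin{defi}
The class $\delta(W)\in\Ext^p_S(\wedge^pM,F^*W)$ is the composition
$$\wedge^pM[-p]\simeq\tK\to D^pW\to F^*W.$$
Up to sign, it is the push-out of the $p$-extension (\ref{koszul}) along the surjection in (\ref{frob}).
\end{defi}

For a morphism of varieties $f\colon T\to S$ we have $f^*\delta(W)=\delta(f^*W)$.

\begin{cor}\label{split}
If some morphism $\R\pi_*\O\to\R^1\pi_*\O[-1]$ induces the identity on $\cH^1$, then $\delta(W)=0$.
\end{cor}

\begin{proof}
By (\ref{frob}), $\cK_p(W)$ is a subcomplex of $\tK$ with quotient $F^*W$. This gives a distinguished triangle
$$F^*W[-1]\to\cK_p(W)\to\wedge^pM[-p]\xrightarrow{\delta(W)}F^*W,$$
whose first arrow is an isomorphism on $\cH^1$ because $p\geq2$. By Theorem \ref{formula}, $\cK_p(W)$ is a direct summand of $\R\pi_*\O$. The hypothesis therefore provides a morphism $\cK_p(W)\to\cH^1(\cK_p(W))[-1]$ which is the identity on $\cH^1$. Hence the first arrow has a left inverse, and the last arrow is zero.
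\end{proof}

\begin{exa}
Let $W=L^{-1}$ be a line bundle. Then $\bD^iW=L^{-i}$ for $0\leq i<p$, and $\bD^iW=0$ for $i\geq p$. Each $\cK_n(W)$ is a segment of an exact Koszul complex. Its cohomology sheaves are $\wedge^nM$ in degree $n$ and $\wedge^{n-p}M\otimes L^{-p}$ in degree $n-p+1$. In particular, $\R^1\pi_*\O=M\oplus L^{-p}$. For $B=E^2$ and $S=\P^1$ this is Moret-Bailly's bundle $\O(1)\oplus\O(-p)$. For $B=E^{p+1}$ and $S=\P^p$, the line bundle $\pi^*\O(-1)$ has no cohomology. Its Leray spectral sequence has exactly one non-zero differential,
$$d_p\colon\H^0(\P^p,\wedge^pM(-1))\xrightarrow{\ \sim\ }\H^p(\P^p,\O(-p-1)).$$
\end{exa}

\section{Jacobians}

\begin{theo}\label{jac}
Let $\cA$ be an abelian scheme over a projective $k$-variety $S$, and let $K$ be an algebraically closed field containing $k(S)$. Suppose that $j(\cA_K)$ is prime to $p$. Then there is a projective $k$-variety $T$ with a surjective morphism $T\to S$ such that, for $\pi\colon\cA_T^\vee\to T$, some morphism $\R\pi_*\O\to\R^1\pi_*\O[-1]$ induces the identity on $\cH^1$.
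\end{theo}

\begin{proof}
Put $m=j(\cA_K)$. There are finitely many curves $C_i$ over $K$ and homomorphisms
$$\cA_K\xrightarrow{u_i}\Jac(C_i)\xrightarrow{v_i}\cA_K,\qquad\sum_iv_iu_i=m.$$
Mark three points on each $C_i$. All these data are defined over a finitely generated extension $K_0$ of $k(S)$. The moduli stacks of stable pointed curves are proper. Hence there is a normal projective variety $T$, with $k(T)$ finite over $K_0$, such that $k(S)\subset k(T)$ comes from a morphism $T\to S$ and each $C_i$ extends to a stable pointed curve $\sigma_i\colon\cC_i\to T$, see \cite[2.24, 4.17]{dJ}.

The group scheme $\bPic^0_{\cC_i/T}$ is semiabelian \cite[9.4/1]{BLR}. Over a normal noetherian base, a homomorphism between the generic fibres of two semiabelian schemes extends uniquely \cite[Proposition I.2.7]{FC}. So we get homomorphisms
$$\cA_T\xrightarrow{u_i}\bPic^0_{\cC_i/T}\xrightarrow{v_i}\cA_T,\qquad\sum_iv_iu_i=m.$$
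The homomorphism $u_i$ corresponds to a line bundle on $\cC_i\times_T\cA_T$ which is trivial along the first marked section of $\cC_i$ and along the zero section of $\cA_T$. This line bundle also defines a morphism $h_i\colon\cC_i\to\bPic_{\cA_T/T}$. It sends the marked section to zero, so it lands in $\cA_T^\vee$, the fibres of $\cC_i$ being connected. By construction, the pullback map $h_i^*\colon\cA_T=\bPic^0_{\cA_T^\vee/T}\to\bPic^0_{\cC_i/T}$ is $u_i$.

The Lie algebra of the Picard scheme is functorially the first higher direct image of $\O$ \cite[8.4/1]{BLR}. Thus $\R^1\pi_*\O=\Lie\cA_T$, and $h_i^*\colon\R^1\pi_*\O\to\R^1\sigma_{i*}\O$ is $\Lie(u_i)$. The complex $\R\sigma_{i*}\O$ has no cohomology in degrees greater than $1$, so we can form the composition
$$\R\pi_*\O\xrightarrow{h_i^*}\R\sigma_{i*}\O\to\R^1\sigma_{i*}\O[-1]\xrightarrow{\Lie(v_i)}\R^1\pi_*\O[-1].$$
The sum of these morphisms induces multiplication by $m$ on $\cH^1$, and $m$ is invertible in $k$.
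\end{proof}

Applying Corollary \ref{split} over $T$, we obtain the criterion used in the rest of the paper.

\begin{cor}\label{criterion}
In the setting of Section \ref{s1}, let $S$ be projective. Suppose that $f^*\delta(W)\neq0$ for every surjective morphism $f\colon T\to S$ from a projective variety. Then $p$ divides $j((\cA_W)_K)$ for every algebraically closed field $K\supset k(S)$.\qed
\end{cor}

We next recall how $j$ is related to $1$-cycles. Let $Y$ be an abelian variety of dimension $n$ over an algebraically closed field. A morphism $f\colon C\to Y$ from a smooth projective curve gives a homomorphism $f_*f^*\colon Y^\vee\to\Jac(C)\to Y$. Normalising components and extending by linearity, we attach to each $1$-cycle $Z$ on $Y$ a symmetric homomorphism $\gamma_Z\colon Y^\vee\to Y$. It factors through a product of Jacobians. For a divisor $D$ on $Y$, let $\phi_D\colon Y\to Y^\vee$ be the associated homomorphism. The following lemma is due to Matsusaka \cite{Mat}.

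\begin{lem}\label{mats}
{\rm(a)} The homomorphism $\gamma_Z$ depends only on the numerical class of $Z$.

{\rm(b)} If $Z=D^{n-1}$, then $\gamma_Z\circ\phi_D=\pm(D^n)/n$, with a sign independent of $D$.
\end{lem}

\begin{proof}
Let $\ell$ be a prime different from the characteristic. Up to sign, $\gamma_Z$ acts on Tate modules as contraction with the homology class of $Z$ in $\wedge^2T_\ell Y(-1)$, and $\phi_D$ acts as contraction with ${\rm c}_1(D)$. So (b) is the expansion of a Pfaffian along a row. For the same reason, $\tr(\gamma_Z\phi_D)=\pm2(Z\cdot D)$.

Let $Z$ be numerically trivial and let $\phi$ be a polarisation. The homomorphism $2\phi\gamma_Z\phi$ has the form $\phi_D$, hence $\tr((\gamma_Z\phi)^2)=0$. Since $\gamma_Z\phi$ is fixed by the Rosati involution, which is positive, we get $\gamma_Z=0$.
\end{proof}

In particular, let $\theta$ be a principal polarisation of $Y$. If $m\theta^{n-1}/(n-1)!$ is numerically equivalent to a cycle with integer coefficients, then $j(Y)$ divides $m$.

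\section{Quotients by $\alpha_p$}

\begin{prop}\label{rankone}
Let $T$ be a projective $k$-variety and let $f\colon T\to\P(H_0)$ be a morphism with $\dim f(T)\geq p$. Then $\delta(f^*\O(-1))\neq0$.
\end{prop}

\begin{proof}
Put $L=f^*\O(1)$. Replacing $T$ by a closed subvariety, we may assume that $\dim T=\dim f(T)=p$. A general linear projection then gives a surjective, generically finite morphism $q\colon T\to\P^p$ with $q^*\O(1)=L$.

We first find a non-zero form $c$ on $\P^p$ such that
\begin{equation}\label{test}
c\cdot\H^i(T,L^n)=0\quad\text{for all }n\in\Z\text{ and }0<i<p.
\end{equation}
Choose a direct sum of line bundles $\cE$ on $\P^p$ and a map $\cE\to q_*\O_T$ which is an isomorphism at the generic point. Let $Q$ be the cone of $\cE\to\R q_*\O_T$. The cohomology sheaves of $Q$ are coherent and vanish at the generic point, so a non-zero form annihilates all of them. By the hypercohomology spectral sequence, a fixed power $c$ of this form annihilates $\H^i(\P^p,Q(n))$ for all $i$ and $n$. For $0<i<p$ we have $\H^i(\P^p,\cE(n))=0$, so $\H^i(T,L^n)$ embeds in $\H^i(\P^p,Q(n))$. This proves (\ref{test}). Let $d$ be the degree of $c$.

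For $W=L^{-1}$ the map $D^pW\to F^*W$ is an isomorphism. Dualising (\ref{koszul}) and tensoring with $L^{-p}$, we identify $\delta(W)$, up to sign, with the class of
$$0\to\wedge^pM^\vee\otimes L^{-p}\to\wedge^pH^\vee\otimes L^{-p}\to\cdots\to H^\vee\otimes L^{-1}\to\O_T\to0.$$
Let $\mathcal N$ be the complex formed by the middle terms, with $\mathcal N^{-i}=\wedge^{i+1}H^\vee\otimes L^{-i-1}$ for $0\leq i\leq p-1$. Suppose that $\delta(W)=0$. Then $1\in\H^0(T,\O_T)$ lifts to $\H^0(T,\mathcal N)$. Pulling back by Frobenius, for each $e\geq0$ we get a lift $\xi_e\in\H^0(T,\mathcal N_e)$ of $1$, where $\mathcal N_e=F^{e*}\mathcal N$. The term $\mathcal N_e^{-i}$ is a direct sum of copies of $L^{-(i+1)p^e}$.

Filter the graded module $\bigoplus_n\H^0(T,\mathcal N_e\otimes L^n)$ by the submodules
$${\rm Fil}_0\subset{\rm Fil}_1\subset\cdots\subset{\rm Fil}_{p-1},$$
where ${\rm Fil}_i$ comes from the subcomplex of terms of degree at least $-i$. The last one is the whole module. The quotient ${\rm Fil}_i/{\rm Fil}_{i-1}$ is a subquotient of $\bigoplus_n\H^i(T,\mathcal N_e^{-i}\otimes L^n)$, so by (\ref{test}) it is annihilated by $c$ for $1\leq i\leq p-1$. Therefore $c^{p-1}\xi_e$ lies in ${\rm Fil}_0$. In other words, it comes from a direct sum of copies of
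$$\H^0(T,L^{(p-1)d-p^e}).$$
This group is zero when $p^e>(p-1)d$. But $c^{p-1}\xi_e$ maps to $q^*c^{p-1}\in\H^0(T,L^{(p-1)d})$, which is non-zero. This is a contradiction.
\end{proof}

\begin{theo}\label{main}
Let $K\supset k$ be an algebraically closed field, let $B$ be an abelian variety over $k$, and let $G\subset B_K$ be isomorphic to $\alpha_p$. If the field of definition of the line $\Lie G$ has transcendence degree at least $p$ over $k$, then $p$ divides $j(B_K/G)$. If, moreover, $B$ is a product of Jacobians, then $j(B_K/G)=p$.
\end{theo}

\begin{proof}
The line $\Lie G$ is a $K$-point of $\P(H_0)$. Let $S\subset\P(H_0)$ be the closure of its image and put $W=\O(-1)|_S$. Then $\dim S\geq p$, the field $k(S)$ is contained in $K$, and $B_K/G=(\cA_W)_K$. By Proposition \ref{rankone}, the hypothesis of Corollary \ref{criterion} holds, which proves the first statement. Since $p$ kills $G$, multiplication by $p$ on $B_K/G$ factors through $B_K$. This proves the second.
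\end{proof}

In particular, if $E$ is supersingular and $g>p$, the generic quotient $E^g/\alpha_p$ is not a direct factor of a product of Jacobians. The next proposition shows that a lower bound of this size on $g$ is necessary. It leaves the case $g=p$ open.

\begin{prop}\label{converse}
Let $E$ be a supersingular elliptic curve over an algebraically closed field of characteristic $p$. Let $g<p$, and let $G\subset E^g$ be a subgroup scheme of height one. Then $A=E^g/G$ is a direct factor of a product of Jacobians.
\end{prop}

\begin{proof}
As $j(A)$ divides $p$, it is enough to show that $j(A)$ is prime to $p$. The ring $\End(E)$ surjects onto $\F_{p^2}$, so it contains an imaginary quadratic order $R$ with $R/p\simeq\F_{p^2}$. The diagonal action of $R$ on $E^g$ is by scalars on the Lie algebra, so it preserves $G$. Hence $R$ acts on $A$, and $u\in R$ has degree $(u\bar u)^g$ on $A$.

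Let $Y=A\times A^\vee$. For a $1$-cycle $Z$ on $Y$, let $\varepsilon(Z)\in\End(A)$ be the component of $\gamma_Z\colon A^\vee\times A\to A\times A^\vee$ from $A$ to $A$. It factors through a product of Jacobians. Let $P_u$ be the pullback of the Poincar\'e divisor class by $u\times{\rm id}$. It is additive in $u$, and
$$\phi_{P_u}(x,y)=(u^\vee y,ux),\qquad(P_u^{2g})=(-1)^g(2g)!\,(u\bar u)^g.$$
Lemma \ref{mats} gives
\begin{equation}\label{poincare}
\varepsilon(P_u^{2g-1})=\pm(2g-1)!\,u^{g-1}\bar u^{g}.
\end{equation}
Polarising this identity, we obtain
$$\varepsilon(P_{u_1}\cdots P_{u_{2g-1}})=\pm(g-1)!\,g!\sum_{|I|=g-1}\ \prod_{i\in I}u_i\prod_{i\notin I}\bar u_i,$$
where $I$ runs over subsets of $\{1,\ldots,2g-1\}$. Modulo $p$ we have $\bar u_i=u_i^p$. Since $g<p$, the right-hand side reduces to a non-zero polynomial of degree less than $p^2$ in each variable, so it takes a non-zero value on $\F_{p^2}^{2g-1}$. Thus some $w\in R\setminus pR$ factors through a product of Jacobians. So does the integer $w\bar w$, which is prime to $p$.
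\end{proof}

\section{The integral Tate conjecture}

To obtain principal polarisations we take $W$ to be Lagrangian. Let $H$ be a vector space of dimension $2m$ over $k$ with a non-degenerate alternating form. Let $S$ be its Lagrangian Grassmannian, with tautological subbundle $W\subset H\otimes\O_S$.

The first lemma says that $S$ is a derived splinter in the sense of \cite{B}. This is a known consequence of global $F$-regularity; we include the short argument.

\begin{lem}\label{splinter}
Let $f\colon T\to S$ be a surjective morphism from a projective variety. Then $\O_S\to\R f_*\O_T$ has a left inverse. Consequently, $f^*$ is injective on the cohomology of every vector bundle on $S$.
\end{lem}

\begin{proof}
Choose an effective divisor $D$ with affine complement $U$, such that all $\R^if_*\O_T$ and the cokernel of $\O_S\to f_*\O_T$ are locally free on $U$. Then a left inverse exists over $U$. We have
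$$\Hom_U(\R f_*\O_T|_U,\O_U)=\varinjlim_n\Hom_S(\R f_*\O_T,\O_S(nD)).$$
So, after replacing $D$ by a multiple, the inclusion $\O_S\to\O_S(D)$ factors through $\R f_*\O_T$. It follows that, for every $e\geq0$, the natural map $\O_S\to F^e_*\O_S(D)$ factors as
$$\O_S\to\R f_*\O_T\to\R f_*F^e_*\O_T=F^e_*\R f_*\O_T\to F^e_*\O_S(D).$$
Generalised flag varieties are globally $F$-regular \cite{LRT}: for every effective divisor $D$, the map $\O_S\to F^e_*\O_S(D)$ has a left inverse for some $e$. This proves the first statement. The second follows by the projection formula.
\end{proof}

For $m\geq1$ consider the two projections
$$S\xleftarrow{\ \rho\ }\P(W)\xrightarrow{\ q\ }\P(H)=\P^{2m-1}.$$

\begin{lem}\label{vanishing}
We have $\R q_*\O=\O$ and $\R q_*\rho^*\wedge^iW=0$ for $i\geq2$. The inclusion $\O(-1)\subset\rho^*W$ induces an isomorphism $\O(-1)\simeq\R q_*\rho^*W$. Moreover, $\R\Gamma(S,\O)=k$ and $\R\Gamma(S,\wedge^iW)=0$ for $i\geq1$.
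\end{lem}

\begin{proof}
We use induction on $m$. The last sentence of the lemma holds trivially for $m=0$. For $m\geq1$, the fibre of $q$ over a line $l$ is the Lagrangian Grassmannian of $l^\perp/l$, and $W'=\rho^*W/\O(-1)$ restricts to its tautological subbundle. The last sentence for $m-1$, together with base change, gives $\R q_*\O=\O$ and $\R q_*\wedge^iW'=0$ for $i\geq1$. The statements about $\R q_*$ now follow from the exact sequences
$$0\to\wedge^{i-1}W'\otimes\O(-1)\to\rho^*\wedge^iW\to\wedge^iW'\to0.$$
Taking cohomology on $\P(H)$ and using $\R\rho_*\O=\O_S$ gives the last sentence for $m$.
\end{proof}

\begin{prop}\label{lagrangian}
If $m=p$, then $\delta(W)\neq0$.
\end{prop}

\begin{proof}
For a complex $\cE$ on $S$, put $h(\cE)=\R\Gamma(S,\cE\otimes\det W)$. Duality for the projective bundle $\rho$ gives $\R\rho_*\O(-p-n)=D^nW\otimes\det W[1-p]$ for $n\geq0$. Hence
$$h(\wedge^iW\otimes D^nW)=\R\Gamma\big(\P^{2p-1},\,\R q_*\rho^*\wedge^iW\otimes\O(-p-n)\big)[p-1].$$
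Lemma \ref{vanishing} now shows the following.
\begin{enumerate}
\item[(a)] $h(D^nW)=0$ for $0\leq n\leq p-1$.
\item[(b)] $h(\wedge^iW\otimes D^{p-i}W)=0$ for $2\leq i\leq p$.
\item[(c)] The functor $h$ sends the comultiplication $\Delta\colon D^pW\to W\otimes D^{p-1}W$ to an isomorphism. Indeed, $\Delta$ is induced by $\O(-2p)\to\rho^*W\otimes\O(1-2p)$.
\end{enumerate}
By (a), the projection $\tK\to D^pW$ induces an isomorphism
$$h(\wedge^pM[-p])\simeq h(D^pW).$$
The left-hand side is $k[-p]$, because $\wedge^pM\otimes\det W\simeq\O_S$. So it suffices to show that $h(D^pW)\to h(F^*W)$ has a left inverse.

Consider the part of weight $p$ of the de Rham complex of $\Sym(W^\vee)$ over $\O_S$:
$$\Sym^pW^\vee\xrightarrow{d}W^\vee\otimes\Sym^{p-1}W^\vee\xrightarrow{d}\wedge^2W^\vee\otimes\Sym^{p-2}W^\vee\xrightarrow{d}\cdots\xrightarrow{d}\wedge^pW^\vee.$$
By Cartier's theorem it is exact in degrees at least $2$. Its sheaf $\mathcal Z$ of closed $1$-forms is generated by the exact forms and the forms $x^{p-1}dx$ with $x\in W^\vee$. The multiplication map $W^\vee\otimes\Sym^{p-1}W^\vee\to\Sym^pW^\vee$ kills the exact forms, by Euler's identity, and sends $x^{p-1}dx$ to $x^p$. So it maps $\mathcal Z$ into $F^*W^\vee\subset\Sym^pW^\vee$.

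Dually, we have an exact sequence of vector bundles
$$0\to\wedge^pW\to\cdots\to\wedge^2W\otimes D^{p-2}W\to W\otimes D^{p-1}W\to\mathcal Z^\vee\to0,$$
and the composition
$$D^pW\xrightarrow{\Delta}W\otimes D^{p-1}W\to\mathcal Z^\vee$$
factors through $F^*W$. By (c) and (b), the functor $h$ sends both of these arrows to isomorphisms. This provides the required left inverse.
\end{proof}

We now construct the abelian variety of Theorem \ref{i2}. Let $E$ be a supersingular elliptic curve over $k$. Moret-Bailly \cite{MB1,MB2} showed that $E^2$ has an ample divisor class $\lambda_0$ such that $\ker\phi_{\lambda_0}$ is the Frobenius kernel $\alpha_p^2$. Thus $(\lambda_0^2)=2p$. Let $B=(E^2)^p$ and $\lambda=\lambda_1+\cdots+\lambda_p$, where $\lambda_i$ is the pullback of $\lambda_0$ from the $i$-th factor. In the notation of Section \ref{s1}, we have $H_0=H=\Lie B$ and $\ker\phi_\lambda=N\simeq\alpha_p^{2p}$.

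The group $\alpha_p$ is its own Cartier dual. So the commutator pairing of $\lambda$ on $N$ is given by a non-degenerate bilinear form on $H$, and a subgroup of $N$ is isotropic if and only if its Lie algebra is. Every subgroup of order $p$ is isotropic \cite[\S23, Lemma 1]{Mum}, hence the form is alternating, also when $p=2$.

Let $S$ be the Lagrangian Grassmannian of $H$, let $K$ be an algebraic closure of $k(S)$, and put $A=(\cA_W)_K$. The kernel of $\varphi\colon B_K\to A$ is isotropic of order $p^p$. By \cite[\S23, Corollary to Theorem 2]{Mum}, we have $\lambda=\varphi^*\theta$ for a divisor class $\theta$ on $A$. Comparing degrees shows that $\theta$ is a principal polarisation.

\begin{theo}\label{tate}
The supersingular principally polarised abelian variety $(A,\theta)$ of dimension $2p$ has $j(A)=p$. For $p\leq c\leq2p-1$, the class $m\theta^c/c!$ is numerically equivalent to a cycle with integer coefficients if and only if $p$ divides $m$. For these $c$, the class $\theta^c/c!$ has order $p$ in the cokernel of the cycle map
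$${\rm CH}^c(A)\otimes\Z_p\to\H^{2c}_{\rm cris}(A)^{F=p^c}$$
to integral crystalline cohomology.
\end{theo}

\begin{proof}
By Proposition \ref{lagrangian} and Lemma \ref{splinter}, the hypothesis of Corollary \ref{criterion} holds. So $p$ divides $j(A)$. Multiplication by $p$ on $A$ factors through $E_K^{2p}$, hence $j(A)=p$.

Suppose that $m\theta^c/c!$ is numerically equivalent to a cycle $Z$ with integer coefficients. Then $Z\cdot\theta^{2p-1-c}$ is numerically equivalent to
$$m\cdot\frac{(2p-1)!}{c!}\cdot\frac{\theta^{2p-1}}{(2p-1)!}.$$
By Lemma \ref{mats}, $p$ divides $m(2p-1)!/c!$. Since $c\geq p$, the integer $(2p-1)!/c!$ is prime to $p$. Thus $p$ divides $m$.

Conversely, we have $\lambda_i^3=0$, and $\lambda_i^2/2$ is $p$ times the class of a fibre of the $i$-th projection $B\to E^2$. Hence $\lambda^c/c!$ is the class of a cycle with integer coefficients, both numerically and in cohomology. So is $\varphi_*(\lambda^c/c!)=p^p\theta^c/c!$. The same is clearly true of $\theta^c$. As $\gcd(p^p,c!)=p$, it is true of $p\theta^c/c!$.

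Finally, the crystalline cohomology of $A$ is the exterior algebra on $\H^1_{\rm cris}(A)$. So $\theta^c/c!$ is an integral class, and Frobenius multiplies it by $p^c$. If it came from ${\rm CH}^c(A)\otimes\Z_p$, its numerical class would lie in the $\Z_p$-span of the lattice of cycles modulo numerical equivalence. Then a multiple of it by an integer prime to $p$ would lie in this lattice, which we have excluded.
\end{proof}

\begin{rem}
Theorem \ref{main} gives counterexamples over fields of transcendence degree $p$ over $\F_p$. Let $A$ be the generic quotient $E^{p+1}/\alpha_p$ over the algebraic closure of $\F_p(t_1,\ldots,t_p)$, and let $P$ be the Poincar\'e class on $A\times A^\vee$. Formula (\ref{poincare}) with $u=1$ holds for every abelian variety. It shows that the integral class $P^{2p+1}/(2p+1)!$ is not numerically equivalent to a $1$-cycle with integer coefficients.
\end{rem}

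\section{Characteristic zero}

\begin{lem}\label{special}
{\rm(a)} The integer $j(A)$ does not change under extension of algebraically closed fields.

{\rm(b)} Let $\cA$ be an abelian scheme over a noetherian local domain, with geometric generic fibre $A$ and geometric special fibre $A_0$. Then $j(A_0)$ divides $j(A)$.
\end{lem}

\begin{proof}
(a) A factorisation over the larger field spreads out over a variety, and can then be specialised at a closed point.

(b) By (a), we may replace the ring by a discrete valuation ring dominating it. After a finite extension, the curves in a factorisation of $j(A)$ are defined over the fraction field and have semistable reduction. As in the proof of Theorem \ref{jac}, the factorisation extends to the identity components of their Picard schemes. So multiplication by $j(A)$ on $A_0$ factors through an extension of a product of Jacobians by a torus. A homomorphism from this extension to $A_0$ kills the torus.
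\end{proof}

\begin{cor}\label{complex}
Let $p$ be a prime.

{\rm(a)} There is a complex abelian variety $A$ of dimension $p+1$ such that $p$ divides $j(A)$. In particular, some complex abelian threefold is not a direct factor of a product of Jacobians.

{\rm(b)} On a very general complex principally polarised abelian variety of dimension $g\geq2p$, the class of every curve is divisible by $p$.
\end{cor}

\begin{proof}
(a) By Norman and Oort \cite{NO}, every polarised abelian variety over an algebraically closed field of characteristic $p$ lifts to a noetherian local domain of characteristic zero. Lift the generic quotient $E^{p+1}/\alpha_p$. The geometric generic fibre of the lift is defined over a countable algebraically closed field, which embeds in $\C$. Now apply Theorem \ref{main} and Lemma \ref{special}.

(b) The moduli stack of principally polarised abelian varieties is smooth over $\Z$ with irreducible generic fibre. So the geometric generic principally polarised abelian variety of characteristic zero specialises to $A\times E^{g-2p}$, where $A$ is as in Theorem \ref{tate}. As $j(A)$ divides $j(A\times E^{g-2p})$, Lemma \ref{special} shows that $p$ divides $j(X)$ for a very general complex $X$. The class of a curve on $X$ is an integer multiple of the minimal class, and by Lemma \ref{mats} this integer is divisible by $j(X)$.
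\end{proof}

\begin{rem}\label{optimal}
For $p=2$ and $p=3$, part (b) was first proved in \cite{EGFS} and \cite{EGFS2}, respectively. A general complex principally polarised abelian variety is a Jacobian in dimension at most $3$, and is a Prym variety, with $j$ dividing $2$, in dimension at most $5$. By Lemma \ref{special}, for these two primes no principally polarised abelian variety of dimension less than $2p$, in any characteristic, has $j$ divisible by $p$.
\end{rem}

\end{document}
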